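\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[bookmarks=false]{hyperref}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\rL}{\operatorname{L}}
\newcommand{\Eq}{\operatorname{Eq}}
\newcommand{\Ker}{\operatorname{Ker}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\eps}{\varepsilon}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\si}{\sigma}
\newcommand{\actson}{\curvearrowright}

\begin{document}

\begin{center}
{\LARGE\bf Inner amenability implies property Gamma\vspace{0.5ex}\\ for torsion-free groups}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

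\begin{abstract}\noindent
Let $G$ be a torsion-free group with infinite conjugacy classes. We prove that the II$_1$ factor $\rL G$ has property Gamma if and only if $G$ is inner amenable. The same holds for every group with infinite conjugacy classes that contains no infinite direct sum of cyclic groups of prime order. So the criterion proposed by Effros in 1975, which Vaes showed to be false in general, can only fail in the presence of such a subgroup.
\end{abstract}

\section{Introduction}

The first invariant that could tell two II$_1$ factors apart was \emph{property Gamma} of Murray and von Neumann \cite{MvN43}. It asks for trace zero unitaries $x_n$ in the factor $M$ such that $\|x_n y - y x_n\|_2 \to 0$ for each $y \in M$. When $M$ is the von Neumann algebra $\rL G$ of a countable group with infinite conjugacy classes (icc), one would like to read off this property from the group.

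Effros \cite{Ef75} proposed a criterion. Call $G$ \emph{inner amenable} if $G \setminus \{e\}$ carries a mean that is invariant under conjugation. He showed that property Gamma for $\rL G$ forces $G$ to be inner amenable, and asked about the converse (see \cite{BH86} for a survey). Vaes \cite{Va12} found a counterexample, and Li \cite{Li26} recently found a finitely generated one. Both groups are built around an infinite direct sum of finite abelian groups. In both, the almost central vectors of $\ell^2(G)$ come from projections of very small trace, and cannot be replaced by bounded operators. In the positive direction, property Gamma has been established one family at a time: for Thompson's group $F$ in \cite{Jo98}, for Baumslag--Solitar groups in \cite{St06}, for Kida's HNN extensions by Ozawa \cite[Theorem 1.4]{Ki14}, and for further classes in \cite{KT23,BD26}.

We prove that Effros' criterion is correct for all torsion-free groups. More precisely, we show that the direct sum in the two counterexamples is unavoidable: \emph{if $G$ is icc and inner amenable and $\rL G$ does not have property Gamma, then $G$ contains an infinite direct sum of cyclic groups of prime order.} Outside this case, property Gamma for $\rL G$ thus has a purely group theoretic description, and inner amenability depends only on $\rL G$. For groups that do contain such a direct sum, we give a sufficient condition for property Gamma, but no characterization.

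The example of \cite{Va12} was modeled on Schmidt's strongly ergodic action without spectral gap \cite[Example 2.7]{Sc81}, and our result has a counterpart in ergodic theory as well. For every group of automorphisms of a connected compact metrizable abelian group, strong ergodicity is equivalent to spectral gap. This was known for finite dimensional tori \cite{BG15} and solenoids \cite{BF20}, and for generalized Bernoulli shifts \cite{KT08}.

The proof rests on the observation that the power maps $g \mapsto g^k$, and more generally all word maps, commute with conjugation. They turn one almost invariant probability measure into many, without making it any less invariant. We show that the corresponding operators can be spread out so evenly that their sum with random phases is bounded in $\rL^4$. This sum can then be truncated.

Some of the ingredients are borrowed. Deducing the existence of bounded almost invariant elements from a central limit phenomenon is the idea behind \cite{KT08}, and normalized sums over F{\o}lner sets are used to prove property Gamma in \cite{BD26}. Our estimate \eqref{eq.khintchine} is the case $p=4$ of the noncommutative Khintchine inequality \cite{LP86}. Random phases, in a form going back to Haagerup, are applied to central sequences in \cite{IV15}. Products of conjugation invariant means, and the distinction between tuples generating finite and infinite subgroups, appear in Tucker-Drob's work on subgroups of inner amenable groups \cite{TD20}.

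\section{Statement of the results}

All discrete groups are countable. An action on a set is called \emph{amenable} if it has an invariant mean. For a group $K$ and $r \geq 1$, define
$$\cT_r(K) := \bigl\{ (g_1,\ldots,g_r) \in K^r \bigm| \langle g_1,\ldots,g_r \rangle \text{ is infinite} \bigr\} \quad\text{and}\quad \cT(K) := \bigsqcup_{r=1}^\infty \cT_r(K) \; .$$
So $\cT_1(K)$ is the set of elements of infinite order. Automorphisms of $K$ act diagonally on $\cT(K)$. We consider the following condition on $K$.
\begin{itemize}
\item[$(*)$] No subgroup of $K$ is isomorphic to $\bigoplus_{n=1}^\infty \Z/p_n\Z$, where the $p_n$ are prime numbers, not necessarily distinct.
\end{itemize}
Equivalently, each abelian subgroup of $K$ has only finitely many elements of prime order. Condition $(*)$ holds whenever the finite subgroups of $K$ have bounded order, in particular when $K$ is virtually torsion-free.

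\begin{theorem}\label{thm.main}
Let $G$ be an icc group.
\begin{enumerate}
\item If the conjugation action $G \actson \cT(G)$ is amenable, then $\rL G$ has property Gamma. This is the case as soon as some conjugation invariant mean on $G$ gives positive measure to the set of elements of infinite order.
\item Assume that $G$ satisfies $(*)$, for instance that $G$ is torsion-free. Then $\rL G$ has property Gamma if and only if $G$ is inner amenable.
\end{enumerate}
\end{theorem}

Both kinds of subgroup excluded by $(*)$ occur in counterexamples. The group of \cite{Va12} is built on a direct sum with infinitely many distinct primes, and that of \cite{Li26} on $\bigoplus_n \Z/2\Z$.

The behavior of inner amenability under isomorphisms of group von Neumann algebras is discussed in \cite{HK26}. Theorem \ref{thm.main} and Effros' theorem immediately give the following.

\begin{corollary}\label{cor.wstar}
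Let $G$ be an inner amenable icc group satisfying $(*)$. Then every group $H$ with $\rL H \cong \rL G$ is inner amenable. In particular, among torsion-free icc groups, inner amenability is an invariant of the group von Neumann algebra.
\end{corollary}

The proof does not use that the automorphisms are inner. Let $\Gamma$ act on $K$ by automorphisms, written $g \mapsto s \cdot g$, and let $\si$ be the induced action on $\rL K$. We call $\Gamma \actson \rL K$ \emph{strongly ergodic} if $\|x_n - \tau(x_n) 1\|_2 \to 0$ for every sequence $x_n \in \rL K$ that is bounded in operator norm and satisfies $\|\si_s(x_n) - x_n\|_2 \to 0$ for all $s \in \Gamma$.

\begin{theorem}\label{thm.action}
Let $\Gamma$ act by automorphisms on $K$.
\begin{enumerate}
\item If $\Gamma \actson \cT(K)$ is amenable, then $\Gamma \actson \rL K$ is not strongly ergodic.
\item Assume that $K$ satisfies $(*)$. Then $\Gamma \actson \rL K$ is strongly ergodic if and only if $\Gamma \actson K \setminus \{e\}$ is not amenable.
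\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor.compact}
Let $\Gamma$ act by continuous automorphisms on a connected compact metrizable abelian group $X$, equipped with its Haar measure. The action is strongly ergodic if and only if it has spectral gap, meaning that the functions of integral zero in $\rL^2(X)$ contain no sequence of almost invariant unit vectors.
\end{corollary}

\section{Proof of Theorems \ref{thm.main} and \ref{thm.action}}

We write $(u_g)_{g \in K}$ for the canonical unitaries in $\rL K$, so that $\si_s(u_g) = u_{s \cdot g}$. The canonical trace is $\tau$, and $\|x\|_p = \tau(|x|^p)^{1/p}$. If $\Gamma$ acts on a set $Y$ and $S \subset \Gamma$ is finite, we put
$$D_S(\mu) := \sum_{s \in S} \|s \cdot \mu - \mu\|_1 \quad\text{for}\;\; \mu \in \ell^1(Y) \; .$$
This quantity does not increase when $\mu$ is pushed forward by an equivariant map, or restricted to an invariant subset. For probability measures and the diagonal action, $D_S(\mu \times \nu) \leq D_S(\mu) + D_S(\nu)$.

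We use Day's convexity argument in the following standard form. The action $\Gamma \actson Y$ is amenable if and only if for all finite $S \subset \Gamma$ and $\eps > 0$, there is a finitely supported probability measure $\mu$ on $Y$ with $D_S(\mu) < \eps$. If an invariant mean gives measure one to a subset $Y_0 \subset Y$, then $\mu$ can be chosen with support in $Y_0$. Amenability is also equivalent to the existence of almost invariant unit vectors in $\ell^2(Y)$.

For homomorphisms $\al,\be : \Lambda \to K$, consider the subgroup
$$\Eq(\al,\be) := \{w \in \Lambda \mid \al(w) = \be(w)\} \; .$$

\begin{lemma}\label{lem.words}
Let $A$ be a finite set of homomorphisms $\Lambda \to K$. Assume that $\Ker \al$ and $\Eq(\al,\be)$ have infinite index in $\Lambda$ for all $\al \in A$ and all $\be \in A \setminus \{\al\}$. For every $N \geq 1$, there are $w_1,\ldots,w_N \in \Lambda$ with the following properties.
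\begin{enumerate}
\item[(a)] The elements $\al(w_k)$, for $\al \in A$ and $1 \leq k \leq N$, are distinct and different from $e$.
\item[(b)] If $\al,\be \in A$ are distinct, then both $k \mapsto \al(w_k)^{-1} \be(w_k)$ and $k \mapsto \al(w_k) \be(w_k)^{-1}$ are injective.
\end{enumerate}
\end{lemma}

\begin{proof}
For $v,w \in \Lambda$, we have
\begin{align*}
\al(w)^{-1} \be(w) = \al(v)^{-1} \be(v) \quad&\Longleftrightarrow\quad w \in \Eq(\al,\be) \, v \; ,\\
\al(w) \be(w)^{-1} = \al(v) \be(v)^{-1} \quad&\Longleftrightarrow\quad w \in v \, \Eq(\al,\be) \; .
\end{align*}
Suppose that $w_1,\ldots,w_{k-1}$ have been chosen. It is then enough to pick $w_k$ outside the following sets:
\begin{itemize}
\item $\al^{-1}(g)$, where $\al \in A$ and $g \in \{e\} \cup \{\be(w_l) \mid \be \in A, \; l < k\}$;
\item $\Eq(\al,\be)$, $\Eq(\al,\be) w_l$ and $w_l \Eq(\al,\be)$, where $\al \neq \be$ and $l < k$.
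\end{itemize}
There are finitely many of these, and each is empty or a coset of a subgroup of infinite index. By B.~H.~Neumann's lemma \cite{Ne54}, finitely many cosets of infinite index subgroups never cover a group. So $w_k$ exists.
\end{proof}

The next lemma is the main step. Its constants do not depend on $\Gamma$, $K$, $S$ or $\mu$.

\begin{lemma}\label{lem.bounded}
Let $S \subset \Gamma$ be finite and let $\mu$ be a finitely supported probability measure on $\cT(K)$ with $D_S(\mu) < \eps$. There is a self-adjoint $y \in \rL K$ such that
$$\|y\| \leq 10 \; , \quad \|y - \tau(y) 1\|_2 \geq \frac{2}{5} \quad\text{and}\quad \sum_{s \in S} \|\si_s(y) - y\|_2^2 \leq 2 \eps \; .$$
\end{lemma}

\begin{proof}
The sets $\cT_r(K)$ are invariant, so $D_S(\mu)$ is the sum of the values of $D_S$ on the restrictions of $\mu$ to these sets. Replacing $\mu$ by one of its normalized restrictions, we may assume that $\mu$ lives on a single $\cT_r(K)$. We identify $\cT_r(K)$ with the set of homomorphisms $\F_r \to K$ with infinite image, where $\F_r$ is the free group on $r$ generators.

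Consider all pairs $\al_0,\be_0$ in the support of $\mu$ for which $\Eq(\al_0,\be_0)$ has finite index in $\F_r$, and let $\Lambda$ be the intersection of these finitely many subgroups. Then $\Lambda$ has finite index in $\F_r$. Let $\nu$ be the image of $\mu$ under the restriction map $\Hom(\F_r,K) \to \Hom(\Lambda,K)$, and let $A$ be the support of $\nu$.

The set $A$ satisfies the assumptions of Lemma \ref{lem.words}. Indeed, each $\al \in A$ has infinite image because $\Lambda$ has finite index. If $\al_0,\be_0$ in the support of $\mu$ have distinct restrictions $\al,\be$, then $\Eq(\al_0,\be_0)$ does not contain $\Lambda$ and therefore has infinite index in $\F_r$. Hence $\Eq(\al,\be) = \Eq(\al_0,\be_0) \cap \Lambda$ has infinite index in $\Lambda$.

Put $N = 2|A|^2$, take $w_1,\ldots,w_N \in \Lambda$ as in Lemma \ref{lem.words} and define
$$x_k := \sum_{\al \in A} \nu(\al)^{1/2} \, u_{\al(w_k)} \quad\text{for}\;\; 1 \leq k \leq N \; .$$
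By (a), the $x_k$ are orthonormal and have trace zero. Let $\mu_k$ be the image of $\mu$ under the $\Gamma$-equivariant map $\Hom(\F_r,K) \to K : \al_0 \mapsto \al_0(w_k)$. Again by (a), we have $x_k = \sum_{g \in K} \mu_k(g)^{1/2} u_g$. Since $(\sqrt{t} - \sqrt{t'})^2 \leq |t-t'|$ for $t,t' \geq 0$, we find
\begin{equation}\label{eq.energy}
\sum_{s \in S} \|\si_s(x_k) - x_k\|_2^2 \leq D_S(\mu_k) \leq D_S(\mu) < \eps \; .
\end{equation}

We have no useful bound on the norm $\|x_k\|_4$ of an individual $x_k$. We can however control the averages
$$a := \frac{1}{N} \sum_{k=1}^N x_k^* x_k \quad\text{and}\quad b := \frac{1}{N} \sum_{k=1}^N x_k x_k^* \; .$$
Expanding the first one gives
$$a - 1 = \sum_{\al \neq \be} \nu(\al)^{1/2} \nu(\be)^{1/2} \; \frac{1}{N} \sum_{k=1}^N u_{\al(w_k)^{-1} \be(w_k)} \; .$$
By (b), each average over $k$ on the right has $\|\cdot\|_2$ equal to $N^{-1/2}$. Therefore,
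$$\|a-1\|_2 \leq N^{-1/2} \Bigl( \sum_{\al \in A} \nu(\al)^{1/2} \Bigr)^2 \leq N^{-1/2} |A| = \frac{1}{\sqrt{2}} \; .$$
As $\tau(a) = 1$, it follows that $\|a\|_2^2 \leq 3/2$. The second half of (b) gives $\|b\|_2^2 \leq 3/2$ in the same way.

Let $z_1,\ldots,z_N$ be independent random variables, uniformly distributed on the unit circle, and put
$$x := \frac{1}{\sqrt{N}} \sum_{k=1}^N z_k x_k \; .$$
We always have $\|x\|_2 = 1$ and $\tau(x) = 0$. The expectation $\E(\overline{z_i} z_j \overline{z_k} z_l)$ equals $1$ if $(i,k) = (j,l)$ or $(i,k) = (l,j)$, and equals $0$ otherwise. Expanding $\|x\|_4^4 = \tau(x^* x x^* x)$, we obtain
\begin{equation}\label{eq.khintchine}
\E \|x\|_4^4 = \|a\|_2^2 + \|b\|_2^2 - \frac{1}{N^2} \sum_{k=1}^N \|x_k\|_4^4 \leq 3 \; .
\end{equation}
Write $Q(x) = \sum_{s \in S} \|\si_s(x) - x\|_2^2$. By \eqref{eq.energy}, $\E \, Q(x) = N^{-1} \sum_k Q(x_k) < \eps$. So the expectation of $\frac{1}{3} \|x\|_4^4 + \frac{1}{\eps} Q(x)$ is less than $2$, and we can fix the $z_k$ such that
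$$\|x\|_4^4 \leq 6 \quad\text{and}\quad Q(x) \leq 2 \eps \; .$$

It remains to truncate. Let $h$ be the real or the imaginary part of $x$, chosen so that $\|h\|_2^2 \geq 1/2$. Then $\tau(h) = 0$, $\|h\|_4^4 \leq 6$ and $Q(h) \leq 2\eps$. Define $f : \R \to \R$ by $f(t) = \max(-10,\min(t,10))$ and put $y = f(h)$. Since $|t - f(t)| \leq t^2/10$ for all $t$, we have $\|h - y\|_2^2 \leq 6/100$. Thus,
$$\|y - \tau(y) 1\|_2 \geq \|h\|_2 - \|h-y\|_2 \geq \frac{1}{\sqrt{2}} - \frac{1}{4} \geq \frac{2}{5} \; .$$
For self-adjoint $h,h' \in \rL K$, let $\lambda$ be the joint spectral measure, at the trace vector, of left multiplication by $h$ and right multiplication by $h'$. Because $f$ is $1$-Lipschitz,
$$\|f(h) - f(h')\|_2^2 = \int |f(t) - f(t')|^2 \, d\lambda(t,t') \leq \int |t-t'|^2 \, d\lambda(t,t') = \|h-h'\|_2^2 \; .$$
Taking $h' = \si_s(h)$, we conclude that $Q(y) \leq Q(h) \leq 2\eps$.
\end{proof}

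When $K$ is torsion-free, $K \setminus \{e\} = \cT_1(K)$ and no further lemma is needed. To treat groups with torsion, we use the following theorem of \v{S}unkov \cite{Su70} (see also \cite[Theorem 5.8]{KW73}): \emph{a locally finite group whose abelian subgroups all satisfy the minimal condition on subgroups is a \v{C}ernikov group. In particular, it has an abelian subgroup of finite index.}

An abelian torsion group with finitely many elements of prime order embeds into a finite direct sum of Pr\"ufer groups, and hence satisfies the minimal condition. So every locally finite group satisfying $(*)$ has an abelian subgroup of finite index.

\begin{lemma}\label{lem.torsion}
Assume that $K$ satisfies $(*)$ and that all $\Gamma$-orbits in $K \setminus \{e\}$ are infinite. If $\Gamma \actson K \setminus \{e\}$ is amenable, then so is $\Gamma \actson \cT(K)$.
\end{lemma}

\begin{proof}
Suppose that $\Gamma \actson \cT(K)$ is not amenable. There are then a finite set $S \subset \Gamma$ and $\delta > 0$ such that $D_S(\mu) \geq \delta$ for all finitely supported probability measures $\mu$ on $\cT(K)$. Restricting to $\cT_r(K)$ and normalizing, we get
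\begin{equation}\label{eq.gap}
\delta \, \nu(\cT_r(K)) \leq D_S(\nu)
\end{equation}
for all $r$ and all finitely supported probability measures $\nu$ on $K^r$. Note that $S$ and $\delta$ do not depend on $r$.

Since the orbits are infinite, every invariant mean on $K \setminus \{e\}$ vanishes on finite sets. Fix such a mean $m$. For $n \geq 1$, the iterated integral
$$m_n(F) := \int \cdots \int F(g_0,\ldots,g_n) \, dm(g_n) \cdots dm(g_0)$$
defines an invariant mean on $K^{n+1}$. It gives measure zero to the tuples with two equal entries, because $m$ vanishes on points. It also gives measure zero to $\cT_{n+1}(K)$, because $\Gamma \actson \cT(K)$ is not amenable. So $m_n(Y_n) = 1$, where $Y_n \subset K^{n+1}$ is the invariant set of tuples whose entries are distinct and generate a finite subgroup.

If $g \in K$ has finite order $d > 1$ and $p$ is the smallest prime dividing $d$, put $\rho(g) = g^{d/p}$. This is an element of prime order. For $y = (g_0,\ldots,g_n) \in Y_n$, define
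$$Z(y) := \bigl\{ \rho(g_i^{-1} g_j) \bigm| 0 \leq i < j \leq n \bigr\} \; .$$
For fixed $i < j$, the map $y \mapsto \rho(g_i^{-1} g_j)$ is equivariant. It therefore sends $m_n$ to an invariant mean on $K \setminus \{e\}$, which vanishes on finite sets. Hence, for every finite set $B \subset K$,
$$m_n\bigl( \{y \in Y_n \mid Z(y) \cap B = \emptyset\} \bigr) = 1 \; .$$
We can thus inductively choose finitely supported probability measures $\nu_n$ on $Y_n$ such that $D_S(\nu_n) < 2^{-n-1} \delta$, and such that $Z(y) \cap Z(y') = \emptyset$ whenever $y$ is in the support of $\nu_n$ and $y'$ is in the support of $\nu_k$ for some $k < n$.

Let $y_1,y_2,\ldots$ be independent random tuples, where $y_n$ has law $\nu_n$. For each $N$, we have $D_S(\nu_1 \times \cdots \times \nu_N) < \delta/2$. By \eqref{eq.gap}, the entries of $y_1,\ldots,y_N$ together generate a finite subgroup with probability at least $1/2$. These events decrease with $N$, so their intersection has probability at least $1/2$. We can therefore fix tuples $y_n$ in the supports of the $\nu_n$ whose entries together generate a locally finite subgroup $L < K$.

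Since $L$ satisfies $(*)$, it has an abelian subgroup $L_0$ of finite index. If $n \geq [L:L_0]$, two of the $n+1$ entries of $y_n$ lie in the same left coset of $L_0$, so that $Z(y_n)$ meets $L_0$. The sets $Z(y_n)$ are disjoint and consist of elements of prime order. So the abelian group $L_0$ has infinitely many elements of prime order, contradicting $(*)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.action}]
1. Write $\Gamma$ as an increasing union of finite sets $S_n$, and choose finitely supported probability measures $\mu_n$ on $\cT(K)$ with $D_{S_n}(\mu_n) < 1/n$. Lemma \ref{lem.bounded} provides $y_n \in \rL K$ with $\|y_n\| \leq 10$, $\|y_n - \tau(y_n)1\|_2 \geq 2/5$ and $\|\si_s(y_n) - y_n\|_2 \to 0$ for all $s \in \Gamma$. So $\Gamma \actson \rL K$ is not strongly ergodic.

2. Suppose that $\Gamma \actson \rL K$ is not strongly ergodic. Take a bounded almost invariant sequence $x_n$ with $\inf_n \|x_n - \tau(x_n)1\|_2 > 0$. After normalization, the Fourier coefficients of $x_n - \tau(x_n)1$ form almost invariant unit vectors in $\ell^2(K \setminus \{e\})$. So $\Gamma \actson K \setminus \{e\}$ is amenable.

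Conversely, suppose that $\Gamma \actson K \setminus \{e\}$ is amenable. If there is a finite orbit $O \subset K \setminus \{e\}$, then $\sum_{g \in O} u_g$ is invariant and not scalar, so the action on $\rL K$ is not strongly ergodic. If all these orbits are infinite, the same conclusion follows from Lemma \ref{lem.torsion} and part 1.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.main}]
Let $\Gamma = G$ act on $K = G$ by conjugation. A bounded sequence in $\rL G$ that asymptotically commutes with every $u_g$ asymptotically commutes with every element of $\rL G$, since the $u_g$ span a $\|\cdot\|_2$-dense subspace. A separable II$_1$ factor has property Gamma if and only if it has a bounded central sequence $x_n$ with $\|x_n - \tau(x_n)1\|_2 \not\to 0$ (see \cite{Di69} and \cite[Section 3]{Co74}). So $\rL G$ has property Gamma exactly when $G \actson \rL G$ is not strongly ergodic, and both parts follow from Theorem \ref{thm.action}. For the second sentence of part 1, restrict the mean to $\cT_1(G)$ and normalize it.
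\end{proof}

\begin{proof}[Proof of Corollary \ref{cor.compact}]
The Pontryagin dual $K$ of $X$ is countable, and it is torsion-free because $X$ is connected. The Fourier transform equivariantly identifies $\rL^\infty(X)$ with $\rL K$, and the functions of integral zero in $\rL^2(X)$ with $\ell^2(K \setminus \{e\})$. So spectral gap means that $\Gamma \actson K \setminus \{e\}$ is not amenable, and part 2 of Theorem \ref{thm.action} applies.
\end{proof}

\end{document}
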